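\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ind}{\mathbf 1}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\cl}{\mathcal C}
\newcommand{\ocl}{\overline{\mathcal C}}
\newcommand{\Cd}{\mathfrak C_\delta}
\newcommand{\Ns}{\mathsf N}
\newcommand{\cs}{\mathsf c}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\Eu}{\mathrm{Eucl}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Leb}{\operatorname{Leb}}
\renewcommand{\Re}{\operatorname{Re}}
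\renewcommand{\Im}{\operatorname{Im}}

\title[Fractional Wick powers and loop soup clusters]{Fractional Wick powers and the asymptotic expansion of Brownian loop soup clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the clusters of a planar Brownian loop soup of central charge $c\in(0,1)$.
We show that the restriction of the multiplicative chaos to a cluster is a deterministic scalar function of the thickness times a convergent power series.
The coefficients of this series are generalized functions supported on the cluster.
They give the renormalized signed fractional powers of the occupation field, whose existence was conjectured by Jego, Lupu and Qian.

We then consider the $\varepsilon$-neighborhood of a cluster, for the Euclidean distance and for the conformal radius.
We express its indicator function through these fields, up to an error which is a positive power of $\varepsilon$.
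This yields an asymptotic expansion to all orders, in $L^2$ and almost surely, into the powers
$|\log\varepsilon|^{-j(1-c/2)-n}$, $j\geq1$, $n\geq0$.
Lupu conjectured an expansion containing only the powers with $j=1$, as for the Wiener sausage and the Gaussian free field.
We prove that this prediction on the exponents fails for every $c\in(0,1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a central charge $c\in(0,1]$, the loops of a planar Brownian loop soup form infinitely many clusters \cite{SW12}.
The area of the $\varepsilon$-neighborhood of a cluster decays like a power of $1/|\log\varepsilon|$, and full expansions are known at both ends of the range of $c$.
For one Brownian path, which plays the role of $c=0$, Le Gall \cite{LG90} expanded the Wiener sausage into integer powers of $1/|\log\varepsilon|$. The coefficients are the renormalized self-intersection local times.
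For $c=1$, the closures of the clusters are the sign components of the Gaussian free field (GFF) \cite{ALS23}.
Lupu \cite{Lup25} expanded their neighborhoods, defined through the conformal radius, into half-integer powers. The coefficients are the odd Wick powers of the GFF.

For $c\in(0,1)$ no Gaussian field is available. Set $\theta=c/2$.
Jego, Lupu and Qian \cite{JLQ25,JLQ23} showed that the clusters have a Minkowski content in an implicit gauge $r^2|\log r|^{1-\theta+o(1)}$.
Summing these contents with random signs, they built a field $h_\theta$, which should be thought of as a signed power $1-\theta$ of the occupation field $L$.
They conjectured that renormalized products $:\!h_\theta L^k\!:$ exist and govern the expansion of the multiplicative chaos of the positive clusters \cite[Section 9]{JLQ23}.
Lupu \cite[Conjecture 9.6]{Lup25} then conjectured that the neighborhood of a cluster expands into the powers $|\log\varepsilon|^{-(n-\theta)}$, $n\geq1$, with the restrictions of these fields as coefficients.
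The most recent progress is due to Enguehard \cite{Eng26} and to Cai and Gao \cite{CG26b}, who determined the crossing probability up to constants. This gives the gauge up to constants, and leaves the higher fields and all correction terms open.

\bigskip

In this work we construct the fields and obtain the whole expansion.
Let $D$ be a bounded simply connected domain and $\LL_D$ a loop soup in $D$ of intensity $\theta\in(0,1/2)$.
Let $\nu_D$ be the intensity measure of its clusters, so that $\int F\,d\nu_D=\E\sum_\cl F(\cl)$.
Let $\M_a$ be the multiplicative chaos of $\LL_D$ of thickness $a$ \cite{ABJL23}, normalized by $\E[\M_a(dz)]=\CR(z,D)^a\,dz$.
Let $\M_a^\cl$ be its restriction to the loops of a cluster $\cl$.
We write $(s)_k=s(s+1)\cdots(s+k-1)$, and use the principal branch for powers of $a$.

\begin{thm}\label{T1}
There are a function $\beta$, holomorphic near $0$ and depending only on $c$, and generalized functions $(\psi_{k,\cl})_{k\geq0}$ supported on the closure $\ocl$ of $\cl$, with the following property. Set
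\[
Z(a)=\frac{a^{1-\theta}}{1+a^{1-\theta}\beta(a)},\qquad
\Psi_\cl(a)=\sum_{k\geq0}\frac{a^k}{k!\,(2-\theta)_k}\,\psi_{k,\cl}.
\]
For every $\eta>0$ there is $r_0>0$ such that, for all $\chi\in C_c^\infty(D)$ and $|a|<r_0$, the series $\chi\Psi_\cl(a)$ converges in $L^2(\nu_D,H^{-\eta}(\C))$.
For every $a\in(0,r_0)$, almost surely, every cluster satisfies
\[
\M_a^\cl=Z(a)\,\Psi_\cl(a).
\]
\end{thm}

Give the clusters independent symmetric signs $\sigma_\cl$.
By orthogonality, the sums $h^{(k)}=\sum_\cl\sigma_\cl\psi_{k,\cl}$ converge in $L^2(\PP,H^{-\eta}_{\rm loc}(D))$.
The chaos $\M_a^+$ of the positive clusters therefore satisfies, for small $a$,
\begin{equation}\label{Eplus}
\M_a^+=\frac12\M_a+\frac{Z(a)}2\sum_{k\geq0}\frac{a^k}{k!\,(2-\theta)_k}\,h^{(k)}.
\end{equation}
We take \eqref{Eplus} as the definition of the fractional Wick powers $h^{(k)}=\,:\!h_\theta L^k\!:$.
The field $h^{(0)}$ is a multiple of $h_\theta$ (Remark \ref{Rfields}).

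\bigskip

Call \emph{holes} of $\cl$ the bounded components of $\C\setminus\ocl$, and define
\[
\Ns^{\Eu}_\varepsilon(\cl)=\{z: d(z,\ocl)<\varepsilon\},\qquad
\Ns^{\CR}_\varepsilon(\cl)=\{z: z\text{ lies in a hole }H,\ \CR(z,H)<\varepsilon\}.
\]
Let $\kappa\in(8/3,4)$ be given by $c=(3\kappa-8)(6-\kappa)/(2\kappa)$.
Let $\hat\mu$ be the shape law of the SLE$_\kappa$ loop measure, viewed as a probability measure on loops $\xi$ that surround $0$ and have logarithmic capacity $1$. Set
\begin{equation}\label{Em}
m_{\CR}(a)=\hat\mu\big[\CR(0,\Int\xi)^a\big],\qquad
m_{\Eu}(a)=\hat\mu\big[d(0,\xi)^a\big],\qquad q_\rho=m_\rho/m_{\CR}.
\end{equation}
Let $\Cd$ be the set of clusters of diameter at least $\delta$ and at distance at least $\delta$ from $\partial D$.
Every cluster belongs to some $\Cd$.

\begin{thm}\label{T2}
Let $\rho\in\{\Eu,\CR\}$ and $\eta>0$. For all small enough $r>0$ and all $\delta>0$,
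\begin{equation}\label{Emain}
\ind_{\Ns^\rho_\varepsilon(\cl)}=\frac1{2\pi i}\int_{|a|=r}q_\rho(a)\,Z(a)\,\Psi_\cl(a)\,\varepsilon^{-a}\,\frac{da}a+R_{\varepsilon}(\cl),
\end{equation}
where the argument of $a$ runs from $-\pi$ to $\pi$, and
$\E\sum_{\cl\in\Cd}\|R_\varepsilon(\cl)\|^2_{H^{-\eta}(\C)}=O(\varepsilon^{2r})$ as $\varepsilon\to0$.
\end{thm}

Write $[a^n]F$ for the $n$-th Taylor coefficient of $F$ at $0$.

\begin{cor}\label{C3}
For every $N\geq1$, as $\varepsilon\to0$,
\begin{equation}\label{Eexp}
\ind_{\Ns^\rho_\varepsilon(\cl)}=
\sum_{\substack{j\geq1,\ n\geq0\\ j(1-\theta)+n\leq N}}
\frac{[a^n]\big(q_\rho\,(-\beta)^{j-1}\,\Psi_\cl\big)}{\Gamma(1-j(1-\theta)-n)}\,
\frac1{|\log\varepsilon|^{\,j(1-\theta)+n}}+o\big(|\log\varepsilon|^{-N}\big).
\end{equation}
This holds in $L^2(\ind_{\Cd}\nu_D,H^{-\eta}(\C))$ for all $\delta,\eta>0$.
Tested against a fixed smooth function, it also holds almost surely for every cluster.
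\end{cor}

The leading term is $\psi_{0,\cl}\,|\log\varepsilon|^{\theta-1}/\Gamma(\theta)$, so the exact Minkowski gauge is $r^2|\log r|^{1-\theta}$.
The terms with $j=1$ form the expansion predicted in \cite{Lup25}. They are not the only ones.

\begin{thm}\label{T4}
For every $c\in(0,1)$, the function $\beta$ is not identically zero.
If $\beta_ma^m$ is the first non-zero term of its Taylor series, then the coefficient of $|\log\varepsilon|^{-(2-c+m)}$ in \eqref{Eexp} is the non-zero field
\[
-\frac{\beta_m}{\Gamma(c-1-m)}\,\psi_{0,\cl}.
\]
Hence neither neighborhood admits an expansion into the powers $|\log\varepsilon|^{-(n-c/2)}$, $n\geq1$, alone.
\end{thm}

So the conjecture of \cite{Lup25} has the right fields, but misses some exponents.
At $c=1$ the analogue of $\beta$ vanishes (Remark \ref{Rone}), which explains why the extra powers are invisible for the GFF.
We do not determine $m$, although we expect $m=0$.
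We also leave aside the assertions of \cite[Conjecture 9.6]{Lup25} on restricting the fields by a sharp spatial cutoff.

\bigskip

The clusters are hard to access directly, but their outer boundaries are not: taken over all generations, they have the SLE loop measure as intensity.
We therefore study the field
\begin{equation}\label{EN}
N_a(x)=\sum_{\gamma\text{ surrounds }x}\CR(x,\Int\gamma)^a,\qquad\Re a>0,
\end{equation}
where $\gamma$ ranges over all outer boundaries.
The key step (Proposition \ref{Pkey}) is that, in $L^2$, the density of very small outer boundaries is an explicit linear functional of the chaos, continued to negative thickness.
It follows that $N_a$ is a deterministic multiple of $\M_a$, plus a term holomorphic at $a=0$.
The fractional Wick powers come from conditioning this holomorphic term on a cluster.
A resampling argument for the shapes of the holes then gives the Euclidean expansion, and justifies the inversion of the Laplace transform in $a$.

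The idea of reading Wick powers from conditional expectations of the chaos comes from the GFF case \cite[Section 7]{Lup25}.
Cai and Gao \cite{CG26a,CG26b} related the SLE loop measure to loop soup observables, and our identity \eqref{Erestr} is a variant of \cite[Proposition 2.1]{CG26b}.

\subsection*{Organization of the article}
Section \ref{S2} recalls the known results that we use and derives the intensity of clusters.
Section \ref{S3} contains two analytic estimates.
In Section \ref{S4} we compare $N_a$ with the chaos and prove Theorem \ref{T1}.
In Section \ref{S5} we prove Theorem \ref{T2}, Corollary \ref{C3} and Theorem \ref{T4}.
Section \ref{S6} lists open questions.

\section{Preliminaries}\label{S2}

\subsection{Conventions}

All statements are covariant under similarities, so we assume $D\subset B(0,1/2)$.
The Sobolev norms decrease with $\eta$, so we fix $\eta\in(0,1)$. We also fix $\chi\in C_c^\infty(D)$ with values in $[0,1]$.
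The letter $\alpha$ denotes a positive constant that depends only on $c$ and $\eta$, and may decrease from line to line.
Constants $C$ may also depend on $D,\chi,\delta$.

For a bounded open set $D'$ we write the Green's function as
$G_{D'}(x,y)=-\log|x-y|+g_{D'}(x,y)$. We set $g_{D'}(x)=g_{D'}(x,x)$ and $\CR(x,D')=e^{g_{D'}(x)}$.
The logarithmic capacity of a continuum lies between a quarter of its diameter and its diameter.
For a random generalized function $T$ we set $\|T\|^2=\E\|\chi T\|^2_{H^{-\eta}(\C)}$.
By the formula for the Bessel potentials (see \cite[Section 2.2]{Lup25}),
\[
\|T\|^2=\iint k(x,y)\,\E\big[T(x)\overline{T(y)}\big]\,dx\,dy,\qquad 0\leq k(x,y)\leq C|x-y|^{2\eta-2},
\]
where $k$ is symmetric and vanishes unless $x,y\in\operatorname{Supp}\chi$.

\subsection{Clusters and outer boundaries}

The soup $\LL_D$ is a Poisson process whose intensity is $\theta$ times the Brownian loop measure.
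A cluster $\cl$ is a maximal collection of loops joined by finite chains of intersecting loops.
Its outer boundary $\gamma=\gamma(\cl)$ is a Jordan curve, with open interior $\Int\gamma$.
We use the following facts.

\begin{enumerate}
\item[(a)] \cite{SW12} The closures of the clusters are disjoint compact subsets of $D$. Finitely many have diameter above a given threshold, and $\#\Cd$ has finite moments of all orders (by the BK inequality).
Given the clusters whose closure meets a fixed closed set, the other loops form a loop soup in the complement of this set and of these closures.
\item[(b)] \cite{JLQ25} A fixed point almost surely belongs to no closure of a cluster.
\item[(c)] \cite{SW12,SSW09} If $\gamma_1$ is the outermost outer boundary surrounding $x$, then for $\Re a\geq0$,
\begin{equation}\label{Ephi}
\E\Big[\Big(\frac{\CR(x,\Int\gamma_1)}{\CR(x,D)}\Big)^a\Big]=\varphi(a):=\frac{-\cos(4\pi/\kappa)}{\cos\big(\pi\sqrt{(1-4/\kappa)^2-8a/\kappa}\big)}.
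\end{equation}
\item[(d)] \cite[Theorem 1]{QW19} Given $\gamma_1$, the corresponding cluster is the conformal image of a random cluster in $\D$ whose law is fixed and M\"obius invariant.
We denote by $P_\gamma$ the image of this law in $\Int\gamma$.
\end{enumerate}

Mark the loop of longest duration in each cluster, apply Mecke's formula to it, and use (a). This gives the Palm formula
\begin{equation}\label{EPalm}
\E\sum_\cl F(\cl,\LL_D\setminus\cl)=\int\E\big[F(\cl,\LL_{D\setminus\ocl})\big]\,\nu_D(d\cl),\qquad F\geq0.
\end{equation}
In particular the holes of a cluster contain independent soups.
Applying (d) in the successive holes around rational points, we get
$\nu_D(d\cl)=\mu_D(d\gamma)P_\gamma(d\cl)$, where $\mu_D$ is the intensity of the outer boundaries.

For a cluster $\cl$, define two functions of $x$:
\[
I_a(x)=\ind_{x\in\Int\gamma}\CR(x,\Int\gamma)^a,\qquad
X_a(x)=\sum_{H\text{ hole of }\cl}\ind_{x\in H}\CR(x,H)^a.
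\]
By M\"obius invariance, $P_\gamma[X_a]=\varphi_{\rm h}(a)I_a$ for $\Re a>0$, where $\varphi_{\rm h}$ is the Laplace transform of a non-negative random variable.
The numbers $V(x,\gamma)=-\log\CR(x,\Int\gamma)\geq0$, for the outer boundaries $\gamma$ surrounding $x$, thus form a delayed renewal process.
It follows that
\begin{equation}\label{EU}
\E[N_a(x)]=U(a)\CR(x,D)^a,\qquad U=\frac{\varphi}{1-\varphi\varphi_{\rm h}},\qquad\varphi_{\rm h}=\frac1\varphi-\frac1U.
\end{equation}
It also follows that the number $\#_n(x)$ of these curves with $V\in[n,n+1)$ has moments of all orders, bounded uniformly in $n$ and $x$.

Let $D'\subset D$ be simply connected and $x\in D'$.
Remove from $D'$ the closures of clusters that are not contained in $D'$, and let $\widetilde D$ be the component of $x$ in what remains.
It is simply connected. The outer boundaries that surround $x$ and lie in $D'$ are those of the soup in $\widetilde D$. By (a) and \eqref{EU},
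\begin{equation}\label{Erestr}
\int\ind_{\gamma\subset D'}\,I_a(x)\,\mu_D(d\gamma)=U(a)\,\E\big[\CR(x,\widetilde D)^a\big],\qquad\Re a>0.
\end{equation}

Finally, no outer boundary crosses an annulus in which some loop of the soup separates the two boundary circles.
Such loops occur independently, with a fixed positive probability, in disjoint dyadic annuli. Hence, if $B(x,s)\subset D$,
\begin{equation}\label{Ecirc}
\PP\big(\text{some outer boundary meets both }\partial B(x,r)\text{ and }\partial B(x,s)\big)\leq C(r/s)^{\alpha},\qquad r<s.
\end{equation}

\subsection{The SLE loop measure and the whole-plane cluster measure}

Let $\Lambda_{D'}(K_1,K_2)$ be the mass of the Brownian loops in $D'$ that meet both $K_1$ and $K_2$.
For disjoint non-polar closed subsets of the sphere, Field and Lawler \cite{FL13} showed that
\[
\Lambda^*(K_1,K_2)=\lim_{R\to\infty}\big(\Lambda_{B(x,R)}(K_1,K_2)-\log\log R\big)
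\]
is finite, independent of $x$ and M\"obius invariant. It is increasing in each set, and
\begin{equation}\label{Ecocycle}
\Lambda^*(K,(D')^c)=\Lambda^*(K,(D'')^c)+\Lambda_{D''}(K,D''\setminus D'),\qquad K\subset D'\subset D''.
\end{equation}

Let $\mu$ be a non-zero measure on Jordan curves that gives finite mass to the curves of diameter at least $\delta$ in any bounded set, for all $\delta>0$.
Suppose that the measures $\ind_{\gamma\subset D'}e^{\theta\Lambda^*(\gamma,(D')^c)}\mu(d\gamma)$, for simply connected $D'$, form a conformally invariant family.
Then $\mu$ is a multiple of Zhan's SLE$_\kappa$ loop measure \cite{Zha21}, by the uniqueness theorem of \cite{BJ24,CG26a}.
This measure is M\"obius invariant. Write the curves surrounding $x$ as $\gamma=x+e^{-u}\xi$, where $\xi$ has capacity $1$. Then
\begin{equation}\label{Eshape}
\ind_{x\in\Int\gamma}\,\mu(d\gamma)=\cs\,du\,\hat\mu(d\xi)
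\end{equation}
for a constant $\cs\in(0,\infty)$.
The variable $\vartheta(\xi)=-\log\CR(0,\Int\xi)\geq0$ is the electrical thickness of $\xi$. By \cite[Theorem 1.3]{ACSW24}, for $\Re a>\kappa/8-1$,
\begin{equation}\label{EA}
A(a):=m_{\CR}(a)=\frac{\sin(\pi(1-\kappa/4))}{\pi(1-\kappa/4)}\,
\frac{\pi\sqrt{(1-\kappa/4)^2-\kappa a/2}}{\sin\big(\pi\sqrt{(1-\kappa/4)^2-\kappa a/2}\big)}.
\end{equation}
Note that $\kappa/8-1<-1/2$. By Koebe's theorem, $m_{\Eu}$ is holomorphic in the same half-plane.

We say that a function \emph{decays fast} on a set if it is $O(e^{-b\sqrt{|a|}})$ there for some $b>0$, as $|\Im a|\to\infty$.
In a strip $-\alpha<\Re a<2$, the functions $\varphi$ and $A$ are holomorphic, have no zeros and decay fast. Their reciprocals are $O(e^{b\sqrt{|a|}})$ for some $b=b(\kappa)$.

\begin{prop}\label{Pnu}
There is a M\"obius invariant measure $\nu$ on clusters such that, for every domain $D'$ with non-polar complement, the intensity of the clusters of $\LL_{D'}$ with closure in $D'$ is
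\begin{equation}\label{Enu}
\nu_{D'}=\ind_{\ocl\subset D'}\,e^{\theta\Lambda^*(\ocl,(D')^c)}\,\nu.
\end{equation}
Moreover $\nu(d\cl)=\mu(d\gamma)P_\gamma(d\cl)$, where $\mu$ is a multiple of the SLE$_\kappa$ loop measure.

Fix $x\in\C$ and restrict $\nu$ to the clusters that have a hole $H$ containing $x$. Then
\begin{equation}\label{Ehole}
\partial H=x+e^{-u}\xi,\qquad\ocl=x+e^{-u}f_\xi(\mathsf K),\qquad
(u,\xi,\mathsf K)\sim\cs\,du\,\hat\mu(d\xi)\,P(d\mathsf K).
\end{equation}
Here $f_\xi(w)=w+O(1)$ maps $\{|w|>1\}$ conformally onto the exterior of $\xi$, and $P$ is a fixed law on compact subsets of $\{|w|\geq1\}$.
\end{prop}

\begin{proof}
Let $D'\subset D''$. A cluster of $\LL_{D''}$ with closure in $D'$ is a cluster of $\LL_{D'}$ that is missed by the independent family of loops leaving $D'$.
So on such clusters $\nu_{D''}=e^{-\theta\Lambda_{D''}(\ocl,D''\setminus D')}\nu_{D'}$.
By \eqref{Ecocycle}, the measures $e^{-\theta\Lambda^*(\ocl,(D')^c)}\nu_{D'}$ for two domains agree on each component of their intersection.
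They define $\nu$, which inherits the M\"obius invariance.

For simply connected $D'\subset\C$, the weight in \eqref{Enu} depends only on $\gamma$. This gives $\nu=\mu(d\gamma)P_\gamma$ and $\mu_{D'}=\ind_{\gamma\subset D'}e^{\theta\Lambda^*(\gamma,(D')^c)}\mu$.
The family $(\mu_{D'})$ is conformally invariant.
The finiteness condition on $\mu$ follows from (a) and Lemma \ref{Lpot} below, applied in a large disk. So the uniqueness theorem identifies $\mu$.

The inversion $z\mapsto1/(z-x)$ sends $\partial H$ to the outer boundary of the image cluster, and preserves $\nu$ and $\mu$.
Together with \eqref{Eshape} this gives \eqref{Ehole}, where $P$ is the image under $w\mapsto1/w$ of the law of the closed cluster in (d).
\end{proof}

\subsection{Multiplicative chaos and integer Wick powers}

For $a\in(0,2)$, the random measure $\M_a$ is a function of $\LL_D$, and
\begin{equation}\label{EGir}
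\E\int F(z,\LL_D)\,\M_a(dz)=\int_D\CR(z,D)^a\,\E\big[F(z,\LL_D\cup\Xi_a^z)\big]\,dz,\qquad F\geq0;
\end{equation}
see \cite[Theorems 1.1 and 1.8]{ABJL23}.
Here $\Xi_a^z$ is an independent family of loops through $z$, whose excursions from $z$ form a Poisson process. For every open set $D'\subset D$ containing $z$,
\begin{equation}\label{EXi}
\PP(\Xi_a^z\subset D')=\big(\CR(z,D')/\CR(z,D)\big)^a.
\end{equation}
In particular $\M_a=\sum_\cl\M_a^\cl$.

Let $:\!L^k\!:$ be Le Jan's renormalized powers of the occupation field \cite{LJ11}. They are mutually orthogonal, and we normalize them to have two-point functions $k!\,(\theta)_k\,G_D^{2k}$.
By \cite[Section 9.3]{JLQ23}, for small $a>0$,
\begin{equation}\label{EWick}
\M_a=\CR(\cdot,D)^a\sum_{k\geq0}\frac{a^k}{k!\,(\theta)_k}:\!L^k\!:.
\end{equation}
We use \eqref{EWick} to define $\M_a$ for complex $a$. Then
\begin{equation}\label{E2pt}
\E[\M_a(x)\M_b(y)]=e^{ag_D(x)+bg_D(y)}\,\mathsf E\big(ab\,G_D(x,y)^2\big),\qquad\mathsf E(s)=\sum_{k\geq0}\frac{s^k}{k!\,(\theta)_k}.
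\end{equation}
Since $(\theta)_k\geq\theta\,2^{-k}k!$, we have $|\mathsf E(s)|\leq\theta^{-1}e^{2\sqrt{2|s|}}$.
Also $G_D(x,y)\leq-\log|x-y|$.
So $a\mapsto\M_a$ is holomorphic and bounded for $\|\cdot\|$ on the disk $|a|<\eta/2$.

\section{Estimates on the loop measure and on holomorphic functions}\label{S3}

\subsection{Brownian loops that meet a small set}

The next lemma says that a small set is felt only through its capacity.
For simply connected domains, \eqref{Epot1} is close to \cite[Proposition 3.3]{FL13}. We need it uniformly over general domains.

\begin{lemma}\label{Lpot}
Let $D'$ be a bounded domain containing $B(x,s)$. Let $K\ni x$ be a continuum of diameter $r$ and capacity $e^{-u}$.
If $r/s$ is below a universal constant, then, with universal error terms,
\begin{align}
\Lambda^*(K,(D')^c)&=-\log(u+g_{D'}(x))+O(r/s),\label{Epot1}\\
g_{D'\setminus K}(y)&=g_{D'}(y)-\frac{G_{D'}(x,y)^2}{u+g_{D'}(x)}+O(r/s),\qquad y\in D'\setminus B(x,s).\label{Epot2}
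\end{align}
\end{lemma}

\begin{proof}
We have $g_{D'}(z,w)=\E_z\log|W_\tau-w|$, where $W$ is a Brownian motion and $\tau$ its exit time from $D'$.
So the gradient in $w$ is $O(1/s)$ on $B(x,s/2)$, uniformly in $z$.
By symmetry, $g_{D'}=g_{D'}(x)+O(r/s)$ on $K\times K$, and $G_{D'}(\cdot,y)=G_{D'}(x,y)+O(r/s)$ on $K$.

Let $p(w)=\int G_{D'}(w,z)e_K(dz)$ be the probability to hit $K$ before $\tau$, where $e_K$ is the equilibrium measure of $K$ in $D'$.
Integrating $p=1$ against the logarithmic equilibrium measure of $K$ gives
\[
1=|e_K|\,\big(u+g_{D'}(x)+O(r/s)\big).
\]
Now $g_{D'}(y)-g_{D'\setminus K}(y)=p(y)\big(G_{D'}(x,y)+O(r/s)\big)$, and $p(y)=|e_K|\big(G_{D'}(x,y)+O(r/s)\big)\leq1$. This proves \eqref{Epot2}.

Let $B=B(x,s/2)$ and let $\omega$ be the uniform law on $\partial B$. By the mean value property,
\[
1-\omega(p)=|e_K|\big(u+\log(s/2)+O(r/s)\big)=\frac{u+\log(s/2)}{u+g_{D'}(x)}\,(1+O(r/s)).
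\]
Let $J(w,dw')$ be the law of the first return to $\partial B$ after hitting $K$, for the motion killed at $\tau$.
Cutting the loops at their successive crossings gives the standard formula (see \cite[Section 2]{Dub09})
\[
\Lambda_{D'}(K,\partial B)=\sum_{k\geq1}k^{-1}\operatorname{tr}J^k=-\log\det(1-J).
\]
By the explicit Poisson kernel of $B$, we have $J=p\otimes\omega+J'$, where $J'$ has a density $O(r/s)$ with respect to $\omega$ and $J'1=0$. Thus
\[
\det(1-J)=\det(1-J')\,\big(1-\omega((1-J')^{-1}p)\big)=\det(1-J')\;\omega\big((1-J')^{-1}(1-p)\big).
\]
The right-hand side is $(1-\omega(p))(1+O(r/s))$. Therefore
\[
\Lambda_{D'}(K,\partial B)=\log(u+g_{D'}(x))-\log(u+\log(s/2))+O(r/s).
\]
Taking $D'=B(x,R)$ and $R\to\infty$ gives $\Lambda^*(K,B^c)=-\log(u+\log(s/2))+O(r/s)$. Then \eqref{Epot1} follows from \eqref{Ecocycle}.
\end{proof}

\subsection{Propagation of fast decay}

\begin{lemma}\label{Lint}
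Let $F$ be holomorphic on $\{x_1<\Re a<x_2,\ |\Im a|>1\}$, with values in a Banach space, and $O(e^{b\sqrt{|a|}})$ there for some $b\geq0$.
Assume that $F$ decays fast on a line $\Re a=x_0\in(x_1,x_2)$.
Then $F$ decays fast on a strip around this line, whose width depends only on $x_0,x_1,x_2$, on $b$ and on the rate of decay.
If $b=0$, it decays fast on every closed substrip.
\end{lemma}

\begin{proof}
Let $b'$ be the rate of decay.
Apply the two-constants theorem to $\log\|F\|$ in the rectangle $\{x_1<\Re a<x_2,\ |\Im a-s|<1\}$, cut along $\Re a=x_0$. For large $|s|$ we get
\[
\log\|F(x+is)\|\leq C+\big(b(1-\omega(x))-b'\omega(x)\big)\sqrt{|s|}.
\]
The harmonic measure $\omega(x)>0$ of the cut does not depend on $s$, and tends to $1$ as $x\to x_0$.
\end{proof}

\section{Decomposition of the multiplicative chaos induced by the clusters}\label{S4}

\subsection{Small outer boundaries and the chaos}

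For a bounded function $h$ on $[0,\infty)$, set
\[
N[h](x)=\sum_{\gamma\text{ surrounds }x}h(V(x,\gamma)),\qquad\hat h(\lambda)=\int h(v)e^{-\lambda v}dv.
\]
Let $\lambda_0=\eta/4$ and
$\varrho(d\lambda)=\cs\,\Gamma(\theta)^{-1}\lambda^{\theta-1}A(-\lambda)\ind_{0<\lambda<\lambda_0}\,d\lambda$.

\begin{prop}\label{Pkey}
For every $n\geq0$ and every measurable $h$ with $|h|\leq\ind_{[n,n+1)}$,
\[
\Big\|N[h]-\int\hat h(\lambda)\,\M_{-\lambda}\,\varrho(d\lambda)\Big\|\leq Ce^{-\alpha n}.
\]
For the soup in $\D$, we have $\big|\E N[h](0)-\int\hat h\,d\varrho\big|\leq Ce^{-\alpha n}$.
\end{prop}

\begin{proof}
We may assume that $n$ is large. For $\gamma=x+e^{-u}\xi$ we have $V(x,\gamma)=u+\vartheta(\xi)$.

\emph{Truncation.}
Let $N'$ be the part of $N[h]$ coming from the curves with $u\geq n/2$.
A discarded curve comes within $e^{-n}$ of $x$ and has diameter at least $e^{-n/2}$.
By \eqref{Ecirc} and the moment bounds on $\#_n$, we get $\|N[h]-N'\|\leq Ce^{-\alpha n}$. Define
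\[
\pi(du)=\cs\,\hat\mu[h(u+\vartheta)]\,\ind_{u\geq n/2}\,du,\qquad
M'=\frac1{\Gamma(\theta)}\int\pi(du)\int_0^{\lambda_0}\lambda^{\theta-1}e^{-\lambda u}\M_{-\lambda}\,d\lambda.
\]
The total variation of $\pi$ is at most $\cs$.
Without the constraint $u\geq n/2$, the field $M'$ would equal $\int\hat h(\lambda)\M_{-\lambda}\varrho(d\lambda)$.
The omitted part has norm at most $C\hat\mu[e^{\lambda_0\vartheta}\ind_{\vartheta>n/2}]\leq Ce^{-n/8}$.
It remains to bound $\|N'-M'\|$.

Write $G=G_D(x,y)$, $\tilde u=u+g_D(x)$ and $\tilde v=v+g_D(y)$.
Let $\mathsf F=\{(x,y):|x-y|\geq e^{-n/8}\}$. On $\mathsf F$ we have $G\leq n/8$, whereas $\tilde u,\tilde v\geq n/2-C$ for $u,v\geq n/2$.
Off $\mathsf F$, the integral of $k(x,y)|x-y|^{-\eta}$ is $O(e^{-\alpha n})$.
We show that $\|N'\|^2$, $\langle N',M'\rangle$ and $\|M'\|^2$ are all equal, up to $O(e^{-\alpha n})$, to
\[
S=\iint_{\mathsf F}k(x,y)\iint(\tilde u\tilde v-G^2)^{-\theta}\,\pi(du)\,\overline\pi(dv)\,dx\,dy.
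\]

\emph{The term $\|N'\|^2$.}
Off $\mathsf F$, the two-point function of $N'$ is bounded.
On $\mathsf F$, the curves $\gamma$ around $x$ and $\gamma'$ around $y$ have diameters at most $4e^{-n/2}$. Their closed interiors $K$ and $K'$ are therefore disjoint.
By \eqref{EPalm} and \eqref{Enu}, the intensity of such pairs has density
\[
\exp\big(\theta\Lambda^*(K,D^c)+\theta\Lambda^*(K',(D\setminus K)^c)\big)
\]
with respect to $\mu\otimes\mu$.
Apply Lemma \ref{Lpot} with $s=e^{-n/8}/2$, first to $K$ in $D$ and then to $K'$ in $D\setminus K$. The density equals
\[
\tilde u^{-\theta}\,(\tilde v-G^2/\tilde u)^{-\theta}+O(e^{-n/4})=(\tilde u\tilde v-G^2)^{-\theta}+O(e^{-n/4}).
\]
By \eqref{Eshape}, $\|N'\|^2=S+O(e^{-\alpha n})$.

\emph{The term $\langle N',M'\rangle$.}
For $|b|<\eta/2$, set
\[
e(b)=\E\iint k(x,y)N'(x)\,dx\,\M_b(dy)-\iint_{\mathsf F}k(x,y)\int\tilde u^{-\theta}e^{b(g_D(y)-G^2/\tilde u)}\pi(du)\,dx\,dy,
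\]
where the first term is understood as the bilinear $H^{-\eta}$ pairing.
This function is holomorphic. It is bounded uniformly in $n$, because $\|N'\|$ and $\|\M_b\|$ are bounded and $G^2/\tilde u\leq G$ on $\mathsf F$.

For real $b>0$ we use \eqref{EGir}.
Adding $\Xi_b^y$ merges some clusters into one and leaves the others unchanged. So $|N'(x)|\leq1+\#_n(x)$ after this operation, and the contribution of the complement of $\mathsf F$ is $O(e^{-\alpha n})$.
On $\mathsf F$, the merged cluster contains $y$, so it is too large to be counted in $N'(x)$.
A curve $\gamma$ counted in $N'(x)$ survives if and only if $\Xi_b^y$ avoids $K$.
By \eqref{EXi} and \eqref{Epot2}, this has probability $e^{-bG^2/\tilde u}+O(e^{-n/4})$.
With \eqref{Epot1}, we obtain $e(b)=O(e^{-\alpha n})$ uniformly for $b\in(0,\eta/2)$.

By the two-constants theorem in the disk slit along $[0,\eta/2)$, the same bound holds on $[-\lambda_0,0]$ with a smaller $\alpha$.
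Now take $b=-\lambda$ and integrate against $\Gamma(\theta)^{-1}\lambda^{\theta-1}e^{-\lambda v}d\lambda\,\overline\pi(dv)$.
On $\mathsf F$ we have $\tilde v-G^2/\tilde u\geq n/3$, so that
\[
\frac1{\Gamma(\theta)}\int_0^{\lambda_0}\lambda^{\theta-1}e^{-\lambda(\tilde v-G^2/\tilde u)}d\lambda=(\tilde v-G^2/\tilde u)^{-\theta}+O(e^{-\alpha n}).
\]
Hence $\langle N',M'\rangle=S+O(e^{-\alpha n})$.

\emph{The term $\|M'\|^2$.}
By \eqref{E2pt}, the two-point function of $M'$ is the integral against $\pi(du)\overline\pi(dv)$ of
\[
\frac1{\Gamma(\theta)^2}\int_0^{\lambda_0}\!\!\int_0^{\lambda_0}(\lambda\lambda')^{\theta-1}e^{-\lambda\tilde u-\lambda'\tilde v}\,\mathsf E(\lambda\lambda'G^2)\,d\lambda\,d\lambda'.
\]
We have $\mathsf E(\lambda\lambda'G^2)\leq\theta^{-1}e^{\sqrt2(\lambda+\lambda')G}$.
Off $\mathsf F$, the expression above is thus at most $C|x-y|^{-\eta}$.
On $\mathsf F$, extending both integrals to infinity costs $O(e^{-\alpha n})$. The extended integral equals
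\[
\sum_{k\geq0}\frac{(\theta)_k}{k!}\,G^{2k}(\tilde u\tilde v)^{-\theta-k}=(\tilde u\tilde v-G^2)^{-\theta}.
\]
So $\|M'\|^2=S+O(e^{-\alpha n})$, and the first claim follows.

In $\D$, \eqref{Epot1} gives $\E N'(0)=\int u^{-\theta}\pi(du)+O(e^{-\alpha n})$.
We write $u^{-\theta}=\Gamma(\theta)^{-1}\int_0^{\lambda_0}\lambda^{\theta-1}e^{-\lambda u}d\lambda+O(e^{-\alpha n})$ and undo the truncation as above.
\end{proof}

\subsection{Analytic continuation}

Let $\Omega=\{-\alpha<\Re a<2\}\setminus(-\alpha,0]$.

\begin{cor}\label{Ccont}
The functions $U(a)$ and $N_a$ extend holomorphically to $\Omega$, the latter for the norm $\|\cdot\|$, and are bounded there for $|\Im a|\geq1$.
There are a scalar function $\beta$ and a field $Q_a$, both holomorphic on a disk $|a|<\alpha$, such that on the slit disk
\begin{equation}\label{EQ}
U(a)=\cs\,\Gamma(1-\theta)A(a)\big(a^{\theta-1}+\beta(a)\big),\qquad N_a=U(a)\M_a+Q_a.
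\end{equation}
\end{cor}

\begin{proof}
Apply Proposition \ref{Pkey} to $h(v)=e^{-av}\ind_{[n,n+1)}(v)$, divided by its supremum, and sum over $n$. For $0<\Re a<2$ we get
\[
N_a=\int\frac{\M_{-\lambda}}{a+\lambda}\,\varrho(d\lambda)+N_a^{\rm reg},\qquad
U(a)=\int\frac{\varrho(d\lambda)}{a+\lambda}+U^{\rm reg}(a).
\]
The regular parts are sums of entire functions which converge normally for $-\alpha<\Re a<2$, after decreasing $\alpha$. This gives the first claim.

Let $F$ be holomorphic on $|a|<2\lambda_0$. Write $F(-\lambda)=F(a)+(F(-\lambda)-F(a))$ and use
$\int_0^\infty\lambda^{\theta-1}(a+\lambda)^{-1}d\lambda=\Gamma(\theta)\Gamma(1-\theta)a^{\theta-1}$. We see that
\[
\frac1{\Gamma(\theta)}\int_0^{\lambda_0}\frac{\lambda^{\theta-1}F(-\lambda)}{a+\lambda}\,d\lambda-\Gamma(1-\theta)a^{\theta-1}F(a)
\]
is holomorphic on $|a|<\lambda_0$. Taking $F=A$, and then $F(a)=A(a)\M_a$, gives \eqref{EQ}.
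\end{proof}

The first identity in \eqref{EQ} defines $\beta$, and hence $Z$. They depend only on $c$.

\subsection{Conditioning on a cluster}

For $T\in L^2(\PP)$, let $\E[T\,|\,\cl]$ be the expectation of $T(\cl\cup\LL_{D\setminus\ocl})$, as in \eqref{EPalm}. Set
\[
\Pi T=\E[T\,|\,\cl]-P_\gamma\big[\E[T\,|\,\cl]\big].
\]

\begin{lemma}\label{LPi}
The map $\Pi$ is a contraction from $L^2(\PP)$ to $L^2(\nu_D)$. The same holds for variables with values in a Hilbert space.
\end{lemma}

\begin{proof}
Let $F$ be a bounded function on some $\Cd$ with $P_\gamma[F]=0$, extended by $0$.
We claim that the off-diagonal terms of $\E|\sum_\cl F(\cl)|^2$ sum to zero. They are absolutely summable by (a).

Consider the ordered pairs $(\cl,\cl')$ in which $\cl$ lies outside $\gamma(\cl')$, and apply \eqref{EPalm} to $\cl'$.
The conditional mean of the sum over $\cl$ depends only on $\gamma(\cl')$, so the total vanishes.
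In the other pairs, $\cl'$ surrounds $\cl$. We apply \eqref{EPalm} to $\cl$ and conclude in the same way.

Thus $F\mapsto\sum_\cl F(\cl)$ extends to an isometry from $\{F\in L^2(\nu_D):P_\gamma[F]=0\}$ into $L^2(\PP)$.
By \eqref{EPalm}, its adjoint is $\Pi$. For Hilbert spaces we sum over coordinates.
\end{proof}

\begin{lemma}\label{Lproj}
The measure $\M_a^\cl$ is a function of $\cl$. For $\Re a>0$, respectively for $a\in(0,\eta/2)$,
\begin{equation}\label{Eproj}
\Pi N_a=U(a)\big(X_a-\varphi_{\rm h}(a)I_a\big),\qquad
\Pi\M_a=\M_a^\cl+X_a-I_a/\varphi(a).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{EPalm} and \eqref{EU}, $\E[N_a\,|\,\cl]$ equals $I_a+U(a)X_a$ plus the contribution of the soup outside $\gamma$.
This contribution and $I_a$ depend only on $\gamma$. The first formula follows.

Fix a test function $f\geq0$. Weight the measure \eqref{EPalm} on pairs $(\cl,\LL_D\setminus\cl)$ by $\M_a^\cl(f)$.
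By \eqref{EGir}, we obtain a mixture over $z$ of the joint laws of the cluster of $\Xi_a^z$ and of the remaining loops.
By (a), given this cluster, the remaining loops are still a soup in its complement.
So the weight does not depend on them, and $\M_a^\cl$ is a function of $\cl$.

The clusters of $\LL_D\cup\Xi_a^z$ that do not contain $\Xi_a^z$ are the clusters of $\LL_D$ that $\Xi_a^z$ avoids. So \eqref{EGir} and \eqref{EXi} give
\[
\E[\M_a\,|\,\cl]=\M_a^\cl+\CR(\cdot,D\setminus\ocl)^a.
\]
The last term is $X_a$ plus a function that depends only on $\gamma$.

It remains to compute $P_\gamma[\M_a^\cl]$. Let $D'$ and $\widetilde D$ be as in \eqref{Erestr}, with $x=z$.
The closure of the cluster of $\Xi_a^z$ lies in $D'$ if and only if $\Xi_a^z\subset\widetilde D$, almost surely.
By \eqref{EGir}, \eqref{EXi} and \eqref{Erestr}, for $z\in D'$,
\[
\int\ind_{\gamma\subset D'}\,\M_a^\cl(dz)\,\nu_D(d\cl)=\E\big[\CR(z,\widetilde D)^a\big]\,dz
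=\frac{dz}{U(a)}\int\ind_{\gamma\subset D'}\,I_a(z)\,\mu_D(d\gamma).
\]
Let $D'$ range over the simply connected domains made of finitely many dyadic squares.
For the curves whose closed interior contains $z$, the events $\{\gamma\subset D'\}$ with $z\in D'$ form a generating $\pi$-system. Hence
\begin{equation}\label{Emean}
P_\gamma[\M_a^\cl]=I_a/U(a).
\end{equation}
Since $1/U+\varphi_{\rm h}=1/\varphi$, the second formula follows.
\end{proof}

\begin{lemma}\label{LI}
The map $a\mapsto\chi I_a$ is holomorphic and bounded on $\{\Re a>-\alpha\}$, with values in $L^2(\nu_D,H^{-\eta}(\C))$.
\end{lemma}

\begin{proof}
Let $\alpha_0$ be the exponent in \eqref{Ecirc}, and take $0<b<\min(\alpha_0/4,\eta)$.
For $\Re a\geq-b$ we have $|I_a|\leq I_{-b}$, and $2I_{-b}(x)I_{-b}(y)\leq I_{-2b}(x)+I_{-2b}(y)$.
A curve that surrounds $x$ and $y$ and satisfies $V(x,\gamma)\geq n$ comes within $e^{-n}$ of $x$, and leaves $B(x,|x-y|)$.
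By \eqref{Ecirc} and the Cauchy--Schwarz inequality, for $x,y\in\operatorname{Supp}\chi$,
\[
\E\sum_{\gamma\text{ surrounds }x,y}I_{-2b}(x)\leq C\sum_{n\geq0}e^{2bn}\Big(1\wedge\frac{e^{-n}}{|x-y|}\Big)^{\alpha_0/2}\leq C|x-y|^{-2b}.
\]
This is integrable against $k$. Holomorphy follows by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

For small $a>0$, \eqref{EU}, \eqref{EQ} and \eqref{Eproj} give
\[
\Pi Q_a=\Pi N_a-U(a)\Pi\M_a=I_a-U(a)\M_a^\cl.
\]
Since $U=\cs\,\Gamma(1-\theta)A/Z$, this says that $\M_a^\cl=Z(a)\Psi_\cl(a)$, with
\begin{equation}\label{EPsi}
\Psi_\cl(a)=\frac{I_a-\Pi Q_a}{\cs\,\Gamma(1-\theta)A(a)}.
\end{equation}
By Corollary \ref{Ccont} and Lemmas \ref{LPi} and \ref{LI}, $\chi\Psi_\cl(a)$ is holomorphic in $L^2(\nu_D,H^{-\eta}(\C))$ on a disk around $0$. The radius of this disk does not depend on $\chi$.
We define $\psi_{k,\cl}=k!\,(2-\theta)_k\,[a^k]\Psi_\cl$.
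These fields are limits of linear combinations of the measures $\M_a^\cl$ with $a>0$.
So they are supported on $\ocl$, and are defined consistently for different $\chi$ and $\eta$. \qed

\begin{rem}\label{Rfields}
The field $\psi_{0,\cl}$ is a limit of positive measures, hence a positive measure. By \eqref{Emean},
\begin{equation}\label{Emean2}
P_\gamma[\Psi_\cl(a)]=\frac{I_a}{\cs\,\Gamma(1-\theta)A(a)}.
\end{equation}
So $P_\gamma[\psi_{k,\cl}]$ is a polynomial of degree exactly $k$ in $\log\CR(\cdot,\Int\gamma)$ on $\Int\gamma$, and the fields $\psi_{k,\cl}$ are linearly independent.

By \eqref{Eplus} and \eqref{EWick}, $2\CR(\cdot,D)^{-a}\M_a^+-1=Z(a)(h^{(0)}+o(1))$ as $a\to0$.
In \cite{JLQ23}, $h_\theta$ is defined as the non-trivial limit of the left-hand side after a deterministic normalization. So $h^{(0)}$ is a multiple of $h_\theta$.

Multiplying $\Psi_\cl(a)$ by $e^{-ga}$ replaces $\psi_{n,\cl}$ by $\sum_k\binom nk\frac{(2-\theta)_n}{(2-\theta)_k}(-g)^{n-k}\psi_{k,\cl}$.
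This is the change of normalization rule for the Laguerre polynomials of order $1-\theta$, which are the polynomials expected in \cite{JLQ23,Lup25}.
\end{rem}

\section{Asymptotic expansion of the neighborhoods of clusters}\label{S5}

Throughout this section $t=|\log\varepsilon|$.
We fix $\delta>0$, take $\chi=1$ near $\{z\in D:d(z,\partial D)\geq\delta\}$, and work in the space
$\mathcal H=L^2(\ind_{\Cd}\nu_D,H^{-\eta}(\C))$.

\subsection{Bounds on the scalar functions}

\begin{lemma}\label{Lscalar}
The functions $m_{\CR}$ and $m_{\Eu}$ decay fast on $0\leq\Re a\leq1$.
After decreasing $\alpha$, the function $U$ has no zero in $\Omega$, and $1/U=O(e^{b\sqrt{|a|}})$ there for some $b=b(\kappa)$.
\end{lemma}

\begin{proof}
The function $m_{\CR}=A$ is explicit. For $m_{\Eu}$ we use the inversion $z\mapsto1/z$, which preserves the law of the shape.
It turns $d(0,\xi)$ divided by the capacity into $\CR(0,\Int\xi)/\max_\xi|z|$. By \eqref{Eshape},
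\[
\int\ind_{\gamma\subset\D}\,I_a(0)\,\mu(d\gamma)=\cs\,m_{\Eu}(a)/a,\qquad\Re a>0.
\]
Let $J_R(a)$ be the same integral with $\mu_{R\D}$ in place of $\mu$.
By \eqref{Epot1} and dominated convergence, $(\log R)^\theta J_R(a)\to\cs\,m_{\Eu}(a)/a$ as $R\to\infty$.
By \eqref{Erestr}, $|J_R(a)/U(a)|\leq J_R(1)/U(1)$ on the line $\Re a=1$. On this line, therefore,
\[
|m_{\Eu}(a)|\leq C|a|\,|U(a)|\leq C|a|\,|\varphi(a)|.
\]
As $m_{\Eu}$ is bounded on $\{\Re a>-1/2\}$, Lemma \ref{Lint} with $b=0$ gives the first claim.

For $\Re a>0$ we have $U/\varphi-1=\varphi\varphi_{\rm h}/(1-\varphi\varphi_{\rm h})$, with $|\varphi_{\rm h}|\leq1$.
So $U/\varphi-1$ decays fast on $0\leq\Re a<2$.
By Corollary \ref{Ccont} and Lemma \ref{Lint}, it decays fast on $-\alpha<\Re a<2$. Hence $|U|\geq|\varphi|/2$ in $\Omega$ when $|\Im a|$ is large.
The same lower bound holds for $\Re a>0$ by \eqref{EU}, and by continuity on the imaginary axis minus $0$.
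Near $0$, $|U|$ is large by \eqref{EQ}. We conclude by compactness.
\end{proof}

\subsection{Resampling the shape of a hole}

If $x$ lies in a hole $H$, let $e^{-u(x)}$ be the capacity of $\overline H$. Let $\rho(x)$ be $\CR(x,H)$ or $d(x,\partial H)$, according to the choice of $\rho$.
Let $\ell_\rho(v)$ be the $\hat\mu$-probability that $\CR(0,\Int\xi)$, respectively $d(0,\xi)$, is smaller than $e^{-v}$.
Then $\ell_\rho(v)=1$ for $v<0$, and $\ell_\rho(v)\leq Ce^{-v/2}$.
By Lemma \ref{Lscalar} and Fourier inversion, $\ell_\rho$ is Lipschitz. Define
\[
\Delta^\rho_t(\cl,x)=\ind_{\rho(x)<e^{-t}}-\ell_\rho(t-u(x))
\]
if $x$ lies in a hole of $\cl$, and $\Delta_t^\rho(\cl,x)=0$ otherwise.

\begin{prop}\label{Pres}
For $t\geq0$, we have $\|\Delta_t^\rho\|_{\mathcal H}\leq Ce^{-\alpha t}$.
\end{prop}

\begin{proof}
We drop $\rho$ from the notation and assume that $t$ is large.
By \eqref{Enu} and the monotonicity of $\Lambda^*$, we have $\nu_D\leq C\nu$ on $\Cd$.
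Let $w(\cl)\in[0,1]$ be a Lipschitz function of the diameter of $\cl$ and of $\max_{\ocl}|z|$. We choose it equal to $1$ on $\Cd$, and equal to $0$ unless $\cl\subset B(0,2)$ and the diameter is at least $\delta/2$.
Let $\mathfrak D$ be the set of clusters in $B(0,3)$ of diameter at least $\delta/4$. Then $\nu(\mathfrak D)<\infty$.
For $f$ with $\|f\|_\infty+\|\nabla f\|_\infty\leq1$, set $\Theta(\cl)=\int f(x)\Delta_t(\cl,x)\,dx$. We first prove that
\begin{equation}\label{ETheta}
\int w\,|\Theta|^2\,d\nu=\int_{B(0,2)}f(x)\int\Delta_t(\cl,x)\,w(\cl)\,\overline{\Theta(\cl)}\,\nu(d\cl)\,dx\leq Ce^{-\alpha t}.
\end{equation}

Fix $x$ and use the coordinates $(u,\xi,\mathsf K)$ of \eqref{Ehole}.
The value $\Delta_t(\cl,x)$ depends only on $(u,\xi)$, and for each $u$ it has mean zero under $\hat\mu$.
The region $u\leq t/2$ contributes at most $C\int_{-C}^{t/2}\ell(t-u)\,du\leq Ce^{-t/4}$.

For $u>t/2$, let $r=e^{-u}$. We compare $\ocl$ with the compact set $\cl_0=x+r\mathsf K$, in which the hole of $x$ is round.
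The functionals $w$ and $\Theta$ make sense for $\cl_0$, and $\cl_0$ does not depend on $\xi$. Hence
\[
\int\ind_{u>t/2}\,\Delta_t(\cl,x)\,w(\cl_0)\,\overline{\Theta(\cl_0)}\,d\nu=0.
\]
It remains to estimate $w(\cl)\Theta(\cl)-w(\cl_0)\Theta(\cl_0)$.

We have $\ocl=T(\cl_0)$, where $T(y)=x+rf_\xi((y-x)/r)$.
Since $\xi\subset\overline B(0,4)$, the maximum principle gives $|f_\xi(z)-z|\leq5$ for $|z|\geq1$, and Cauchy's estimates give $|f_\xi'(z)-1|\leq C|z|^{-2}$ for $|z|\geq2$.
Set $s=e^{-t/8}$, so that $r\leq s^4$. Then $|T(y)-y|\leq5r$ everywhere, and $|T'(y)-1|\leq Cs$ for $|y-x|\geq s/2$.
In particular $|w(\cl)-w(\cl_0)|\leq Cr$, and both weights vanish unless $\cl\in\mathfrak D$.

Let $y_0$ be a point of a hole $H_0$ of $\cl_0$ with $|y_0-x|\geq s$. Then $y=T(y_0)$ lies in the hole $T(H_0)$ of $\cl$.
The map $T$ is $(1+Cs)$-bi-Lipschitz on $B(y_0,s/4)$. We compare the two terms of $\Delta_t$ at $y$ and at $y_0$.

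The two conformal radii have ratio $|T'(y_0)|$. The two Euclidean distances have ratio $1+O(s)$ as soon as one of them is less than $s/10$.
So the indicator functions agree unless $|\log\rho(y)+t|\leq Cs$.

If both holes have capacity at least $e^{-t/2}$, then both terms involving $\ell$ are $O(e^{-t/4})$.
Otherwise one hole has diameter at most $4s^4$, so that $H_0\subset B(y_0,s/4)$.
The capacities, being transfinite diameters, then have ratio $1+O(s)$. As $\ell$ is Lipschitz, the two terms differ by $O(s)$.

Discard the disk $B(x,s)$ and change variables by $T$ in the rest. We obtain, for $\cl\in\mathfrak D$,
\[
|w(\cl)\Theta(\cl)-w(\cl_0)\Theta(\cl_0)|\leq Cs+C\Leb\{y\text{ in a hole of }\cl:|\log\rho(y)+t|\leq Cs\}.
\]
By \eqref{Ehole} applied at $y$, the integral of the right-hand side over $\mathfrak D$ is $O(s)$. This proves \eqref{ETheta}.

Apply \eqref{ETheta} to multiples of $f(x)=e^{-i\zeta\cdot x}$. The Fourier transform of $\Delta_t$ satisfies
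$\int_{\Cd}|\widehat\Delta_t(\zeta)|^2d\nu_D\leq C(1+|\zeta|)^2e^{-\alpha t}$.
Also, $\Delta_t$ is bounded in $L^2(dx)$. Splitting the frequencies at $|\zeta|=M\geq1$ gives
$\|\Delta_t\|^2_{\mathcal H}\leq CM^4e^{-\alpha t}+CM^{-2\eta}$. Take $M=e^{\alpha t/8}$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Let $\mathsf H$ be the union of the holes of $\cl$. Set
\[
Y^\rho_t=\ind_{\mathsf H}\,\ell_\rho(t-u(\cdot)),\qquad F_\rho(a)=m_\rho(a)\,\ind_{\mathsf H}\,e^{-au(\cdot)},\quad\Re a>0.
\]

\emph{Reduction to $Y^\rho_t$.}
By (b), $\ocl$ has zero area.
The part of $\Ns_\varepsilon^{\Eu}(\cl)$ outside $\gamma$ is contained in the $\varepsilon$-neighborhood of $\gamma$.
By \eqref{Ecirc}, the Cauchy--Schwarz inequality and (a), the sum of the areas of these neighborhoods over $\Cd$ has mean $O(\varepsilon^\alpha)$.
With Proposition \ref{Pres}, we get
\begin{equation}\label{Ered}
\big\|\ind_{\Ns_\varepsilon^\rho(\cl)}-Y_t^\rho\big\|_{\mathcal H}\leq Ce^{-\alpha t}.
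\end{equation}
The function $F_\rho$ is bounded in $\mathcal H$ by $C|m_\rho|$, so it decays fast on $0<\Re a\leq1$. By Laplace inversion,
\begin{equation}\label{Einv}
\ind_{\mathsf H}-Y_t^\rho=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}F_\rho(a)\,e^{at}\,\frac{da}a.
\end{equation}

\emph{Continuation of $F_\rho$.}
For $\Re a>0$ we have $F_\rho=q_\rho F_{\CR}$ and
\[
F_{\CR}(a)=X_a+a\int_0^\infty e^{-at}\Delta_t^{\CR}\,dt.
\]
By Proposition \ref{Pres}, the last term is holomorphic and $O(|a|)$ for $\Re a>-\alpha$. By \eqref{Eproj},
\[
X_a=\Big(\frac1{\varphi(a)}-\frac1{U(a)}\Big)I_a+\frac{\Pi N_a}{U(a)}.
\]
By Corollary \ref{Ccont} and Lemmas \ref{LPi}, \ref{LI} and \ref{Lscalar}, $F_\rho$ therefore extends holomorphically to $\Omega$. The extension is $O(e^{b\sqrt{|a|}})$ for $|\Im a|\geq1$, with $b=b(\kappa)$.
It decays fast on the imaginary axis by continuity. By Lemma \ref{Lint}, it decays fast on $-\alpha<\Re a\leq1$.

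Near $0$, the second formula in \eqref{Eproj} and Theorem \ref{T1} give
\[
X_a=\Pi\M_a+I_a/\varphi(a)-Z(a)\Psi_\cl(a).
\]
This is first an identity for small $a>0$, and it extends to the slit disk. Hence
\[
F_\rho(a)=F_\rho^{\rm reg}(a)-q_\rho(a)Z(a)\Psi_\cl(a),
\]
where $F_\rho^{\rm reg}$ is holomorphic on a full disk around $0$. Letting $a\downarrow0$ shows that $F_\rho^{\rm reg}(0)=\ind_{\mathsf H}$.

\emph{Shifting the contour.}
Let $r>0$ be small. In \eqref{Einv}, move the contour to the path that goes up the line $\Re a=-r$ to the point $-r$, follows the circle $|a|=r$ counterclockwise, and continues up the line.
The two vertical parts contribute $O(e^{-rt})$ in $\mathcal H$.
On the circle, $F_\rho^{\rm reg}$ contributes the residue $\ind_{\mathsf H}$. Therefore
\[
Y_t^\rho=\frac1{2\pi i}\int_{|a|=r}q_\rho(a)Z(a)\Psi_\cl(a)\,e^{at}\,\frac{da}a+O(e^{-rt}).
\]
Together with \eqref{Ered}, this is \eqref{Emain}. \qed

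\subsection{Proof of Corollary \ref{C3}}

In the slit disk, $Z(a)=\sum_{j\geq1}a^{j(1-\theta)}(-\beta(a))^{j-1}$. Thus
\[
q_\rho Z\Psi_\cl=\sum_{j(1-\theta)+n\leq N}a^{j(1-\theta)+n}\,[a^n]\big(q_\rho(-\beta)^{j-1}\Psi_\cl\big)+O(|a|^{N'})
\]
for some $N'>N$.
Collapse the circle in \eqref{Emain} onto the two sides of $[-r,0]$. The remainder contributes $O(t^{-N'})$.
By Hankel's formula, a power $a^s$ contributes $t^{-s}/\Gamma(1-s)+O(e^{-rt})$. This proves \eqref{Eexp} in $\mathcal H$.

Now fix a smooth function $f$. By linearity we may take $f\geq0$.
For $\nu_D$-almost every $\cl$, the series $(\Psi_\cl(a),f)$ converges on a disk of radius larger than $r$, if $r$ is small.
So the main term of \eqref{Emain}, tested against $f$, has the expansion \eqref{Eexp} for each such $\cl$. The collapsed contour also shows that it is a Lipschitz function of $t\geq0$.

Let $t_n=(2/r)\log n$. By Theorem \ref{T2} and the Borel--Cantelli lemma, the tested error at $t_n$ is $O(e^{-rt_n/2})$ for almost every $\cl$.
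The integral of $f$ over $\Ns_\varepsilon^\rho(\cl)$ is monotone in $t$, and $t_{n+1}-t_n=O(e^{-rt_n/2})$.
So the error is $O(e^{-rt/2})$ for all large $t$. \qed

\begin{rem}
The coefficient of $t^{-(1-\theta)-n}$ in \eqref{Eexp} is a non-zero multiple of $\psi_{n,\cl}$ plus a combination of the $\psi_{k,\cl}$ with $k<n$.
By induction, all the fields $\psi_{n,\cl}$ are determined by the closed set $\ocl$. So is $\M_a^\cl$ for small $a$.
\end{rem}

\subsection{Proof of Theorem \ref{T4}}

Suppose that $\beta\equiv0$. By \eqref{EQ} and analytic continuation,
\[
U(a)=\cs\,\Gamma(1-\theta)\,a^{\theta-1}A(a)\qquad\text{for all }a>0.
\]
By \eqref{EA}, this gives $\log U(a)\sim-\pi\sqrt{\kappa a/2}$ as $a\to+\infty$.
On the other hand, \eqref{EU} gives $\varphi\leq U\leq\varphi/(1-\varphi)$ on $(0,\infty)$. By \eqref{Ephi}, $\log U(a)\sim-\pi\sqrt{8a/\kappa}$.
The two asymptotics agree only if $\kappa=4$. Since $\kappa<4$, we have $\beta\not\equiv0$.

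The pair $(j,n)=(2,m)$ contributes the stated field to the coefficient of $t^{-(2-c+m)}$.
No pair with $j=1$ gives this exponent, since $\theta$ is not an integer.
A pair with $j\geq3$ that gives it has $n<m$. Its contribution vanishes because $\beta=O(a^m)$.
The number $c-1-m$ is not an integer, and $\psi_{0,\cl}$ is non-zero in $\mathcal H$ for small $\delta$ by \eqref{Emean2}.
Finally, $2-c+m$ is not of the form $n-c/2$, and the coefficients of an asymptotic expansion are unique. \qed

\begin{rem}\label{Rone}
For $c=1$, the description of clusters as first passage sets (see \cite[Section 2.3]{Lup25}) gives $\varphi_{\rm h}(a)=e^{-\pi\sqrt{2a}}$.
Hence $U(a)=1/\sinh(\pi\sqrt{2a})=A(a)/(\pi\sqrt{2a})$, which corresponds to $\beta=0$ and $Z(a)=\sqrt a$.
Since $4^kk!\,(3/2)_k=(2k+1)!$, the series in Theorem \ref{T1} becomes that of a hyperbolic sine. Then \eqref{Eexp} takes the form of the half-integer expansion in \cite{Lup25}.
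\end{rem}

\section{Conjectures and open questions}\label{S6}

\subsection{The function $\beta$}

By \eqref{EQ}, $\beta$ is determined by the law of the conformal radius under the SLE loop measure in the disk.
A heuristic computation with the annulus partition functions of \cite{ARS22} suggests the following formula, which we neither prove nor use.

\begin{conj}
For $c\in(0,1)$ and $\Re a>0$,
\[
\beta(a)=\frac1{\Gamma(1-\theta)}\int_0^\infty\tau^{-\theta}\Big(\prod_{n\geq1}(1-e^{-2n\tau})^{1-c}-1\Big)e^{-a\tau}\,d\tau.
\]
\end{conj}

This would give $\beta(0)<0$. The first correction to the Minkowski content would then be of order $|\log\varepsilon|^{-(2-c)}$, ahead of every term involving $\psi_{1,\cl}$.
The law of the modulus under the same loop measure is used in \cite{JSW26}, and \cite{CG26b} mentions work in preparation on exact formulas for the loop soup. So the formula may be accessible by those methods.

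\subsection{Other constructions of the fractional powers}

It would be interesting to obtain the fields $h^{(k)}$ from a lattice loop soup, or as limits of products of $h_\theta$ with a regularized occupation field.
Theorem \ref{T4} suggests that the Laguerre counterterms have to be completed by deterministic counterterms containing non-integer powers of the logarithm of the cutoff.

\end{document}
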